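\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{method}[thm]{Method}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{game}[thm]{Game}

\newcommand{\bX}{\mathbf{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\SUB}{\mathrm{SUB}}
\newcommand{\peb}[2]{\langle #1 \mid #2\rangle}
\newcommand{\gnode}[3]{\langle (#1,#2) \mid #3\rangle}

\title{Games on Sets of Structures and the Formula Size of Clique}
\author{Claude}
\date{Autonomous unpublished manuscript}

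\begin{document}
\maketitle

\begin{abstract}
\noindent The obvious formula for $k$-Clique on $n$-vertex graphs tries every set of $k$ vertices. We prove that this is essentially optimal for small-depth formulas with negations and unbounded fan-in: whenever $d\log k=o(\log n)$, formulas of depth $d$ for $k$-Clique need size $n^{(1-o(1))k}$. For fixed $k$, this determines the exponent exactly, at every depth $o(\log n)$. For fixed depth, it covers every $k\le n^{o(1)}$. The classical lower bound, inherited from circuits, is $n^{k/4}$ for fixed $k$. Our proof is phrased as a game that shares two features with multi-structural and syntactic games: a position is a pair of sets of structures, and Duplicator may keep many differently pebbled copies of one structure. In the first part of the paper, we use such copies to show that shallow formulas need size about $n^{r+1}$ to notice a planted tuple in which any $r$ entries look random. In the second part, we hide subgraphs in this way. Besides the result on cliques, we obtain the exact exponent of colored subgraph isomorphism for all complete multipartite patterns, and the asymptotic exponent for almost all patterns. We also show that $k$-Clique needs quantifier rank $k$ in the presence of arbitrary built-in relations.
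\end{abstract}

\section{Introduction}\label{sec:intro}

Deciding whether a graph on $n$ vertices has a clique of size $k$ is a standard test case for the question of whether exhaustive search can be avoided. Exhaustive search yields a monotone formula of depth two and size at most $n^k$. For monotone circuits and fixed $k$, Razborov \cite{Raz85} showed that the exponent $k$ is optimal. Once negations are allowed, the exponent has been unknown even for formulas of constant depth, although superpolynomial lower bounds for that model have been available since the 1980s.

The main lower bounds for $k$-Clique in small depth were proved for circuits. Beame \cite{Bea90} showed that circuits of depth $d$ need size $n^{\Omega(k/d^2)}$ when $k\le\log n$. For fixed $k$, Rossman \cite{Ros08} removed the dependence on the depth and obtained $\omega(n^{k/4})$. His bound holds on Erd\H{o}s--R\'enyi random graphs, where it is nearly tight for circuits \cite{Ama10}. The method was extended to the colored subgraph isomorphism problem $\SUB(G)$, first for circuits \cite{LRR17} and then for formulas \cite{Ros18a,Ros18b,KR20}. Constant-depth formulas of size $O(n^{\mathrm{td}(G)})$ solve $\SUB(G)$, where $\mathrm{td}(G)$ is the tree-depth of the pattern $G$. Kush and Rossman \cite{KR20} raise the challenge of finding the true exponent, and they prove that it is polynomially related to $\mathrm{td}(G)$ for formulas of depth $o(\log n)$. For triangles, Nechiporuk's method gives a cubic lower bound with no restriction on the depth \cite{Sch83}. For large fixed $k$, the best exponent for $k$-Clique that we know of in the literature on non-uniform shallow formulas is the $k/4+O(1)$ inherited from circuits.

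Several neighboring questions have been studied. Kane and Williams \cite{KW19} proved a nearly quadratic formula lower bound for Orthogonal Vectors, and there are recent constant-depth lower bounds for Orthogonal Vectors \cite{CLSS26,Chu26} and for hypercliques \cite{Chu26}. For $k$-OV, $k$-XOR and $k$-SUM with growing $k=n^{o(1)}$, Lin \cite{Lin26} proves that circuits of depth $d$ need size $n^{\Omega_d(\min\{\sqrt k,\log n\})}$, and he obtains $n^{\Omega_d(k)}$ under an unproved hypothesis. A preprint of He \cite{He15} argues that $k$-Clique needs $k$ variables in first-order logic with the BIT predicate, and derives the exponent $(k-3)/2$ for uniform constant-depth circuits. We use none of these results.

In this paper, we settle the question for formulas. Our main result (Theorem~\ref{thm:main}) is that the least size of a formula of depth $d\ge2$ for $k$-Clique is
\[
 n^{(1-o(1))k}\qquad\text{whenever}\qquad d\log k=o(\log n).
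\]
For fixed $k$, this is $n^{k-o(1)}$ at every depth $o(\log n)$. The same bound at every depth $O(\log n)$ would show that $\mathrm{NP}$ is not contained in non-uniform $\mathrm{NC}^1$. For fixed $d$, the result applies to every $k\le n^{o(1)}$. When such a $k$ is unbounded, it also implies that circuits of depth $d$ need $n^{(1-o(1))k/(d-1)}$ gates, which improves Beame's bound both in the exponent and in the range of $k$. We do not determine the exact exponent for circuits.

We phrase our proof as a game resembling those in the work of Carmosino, Fagin, Immerman, Kolaitis, Lenchner and Sengupta \cite{CFIKLS24} on multi-structural games \cite{Imm81,FLRV21} and on their generalization, the syntactic games. In a syntactic game, Spoiler grows a tree whose nodes hold pairs of sets of structures, and he divides a budget among the branches. A closed tree is the parse tree of a separating formula. (Related games for formula size appear in \cite{KW90,AI03,HV15}.) Duplicator's strength is that she need not choose between different pebblings of a structure, since she can keep a copy for each of them.

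Similar copies appear in our argument, as follows. Duplicator takes a random structure, together with $k$ pebbles that plant a solution in it, and she makes one copy for each subset of the pebbles. She then walks down Spoiler's tree, keeping one copy on one side and a whole subcube of copies below it on the other side. When a split cuts through her subcube, she commits to some of the pebbles and continues with a smaller subcube. If Spoiler follows a shallow formula, then a given split forces a commitment to $j$ pebbles with probability only about $n^{-j}$. When she reaches a leaf, the positions of the remaining pebbles are dictated by that leaf. Hence each leaf is reached with probability about $n^{-k}$, and there must be about $n^k$ leaves. The estimate for a single split adapts Rossman's bounds on the number of planted subgraphs to which a gate is sensitive \cite{Ros08,Ros18a}. Multiplying such estimates along a formula is also the principle of his pathset framework \cite{Ros18a,Ros18b}. What is new here is the walk, which collects a factor of nearly $n$ for every pebble, even when $k$ grows.

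The argument requires that proper parts of the solution look random, which is far from true for a clique planted in a sparse Erd\H{o}s--R\'enyi graph. We therefore plant in graphs built from Behrend's convexity argument \cite{Beh46}, in the tradition of Ruzsa and Szemer\'edi \cite{RS78}. For cliques, such graphs are known from the reduction of $k$-SUM to $k$-Clique by Abboud, Lewi and Williams \cite{ALW14}, and from the work of Gowers and Janzer \cite{GJ21}. Using the orthogonal representations of Lov\'asz, Saks and Schrijver \cite{LSS89}, we build them for every $r$-connected pattern $G$, and obtain the lower bound $n^{r+1-o(1)}$ for $\SUB(G)$. This is tight for every complete multipartite graph. A product of many small gadgets then handles growing cliques, and also almost all patterns.

In summary, exhaustive search is essentially the best that shallow formulas can do, both for cliques and for typical patterns. Sections~\ref{sec:calm} and~\ref{sec:copies} develop the method, Section~\ref{sec:gadgets} constructs the hard graphs, and Section~\ref{sec:clique} derives the results, including a consequence for first-order logic with built-in relations.

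\section{Preliminaries}\label{sec:prelims}

Throughout, $n,k\ge2$ and $d\ge1$ are integers, $[n]=\{1,\dots,n\}$, and logarithms are to base~$2$.

\subsection{Formulas}

A \emph{formula} is a rooted tree whose inner nodes are AND and OR gates of arbitrary fan-in, and whose leaves are literals or constants. Negations elsewhere can be pushed to the leaves. The \emph{size} of a formula is its number of leaves. It has \emph{depth $d$} if every branch contains at most $d$ gates. We assume no uniformity.

The input to \emph{$k$-Clique} is a graph on $[n]$, given by one variable for each pair of vertices. Let $G$ be a graph on $[k]$. The input to $\SUB(G)$ is a graph on $[k]\times[n]$ in which $(i,a)$ and $(j,a')$ can be adjacent only if $ij\in E(G)$. The question is whether there are $a_1,\dots,a_k$ such that $(i,a_i)$ and $(j,a_j)$ are adjacent for every $ij\in E(G)$.

A \emph{$p$-random restriction} treats the variables independently, leaving each one free with probability $p$ and otherwise fixing it to a uniform bit. We use the following extension of H\aa stad's switching lemma \cite{Has86}. It is due to Harsha, Molli and Shankar, and we state it in a slightly weakened form.

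\begin{thm}[\cite{HMS23}]\label{thm:hms}
There is an absolute constant $c_0\ge1$ with the following property. Let $g$ have a formula of depth $d$ and size at most $s$, and let $\lambda=\bigl(c_0(1+\frac{\log s}{d})\bigr)^{d}$. For every $p\in[0,1]$ and every integer $t\ge1$, the probability that a $p$-random restriction of $g$ has decision-tree depth at least $t$ is at most $(p\lambda)^t$.
\end{thm}

\subsection{Pebbled boards}

Fix finite nonempty sets $\Lambda_1,\dots,\Lambda_k$ of \emph{labels}. A \emph{slot of color $i$} is a pair $(i,a)$ with $a\in[n]$. A \emph{board} $\bX$ assigns a label from $\Lambda_i$ to each slot of color $i$, for every $i\in[k]$. Boards are the structures on which we play. A \emph{test} is a Boolean function of boards that reads at most two slots, and at most one slot of each color. A \emph{formula over tests} is a formula whose leaves are tests.

Our pebbles carry labels, and they cover the label of the slot on which they lie. For $D\subseteq[k]$, let
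\[
\Omega_D=\prod_{i\in D}\bigl([n]\times\Lambda_i\bigr).
\]
An element $z=(a_i,\ell_i)_{i\in D}$ of $\Omega_D$ is a \emph{placement}, in which pebble $i$ has position $a_i$ and label $\ell_i$. The \emph{pebbled board} $\peb{\bX}{z}$ is the board obtained from $\bX$ by giving slot $(i,a_i)$ the label $\ell_i$, for each $i\in D$. For $S\subseteq D$, we write $z_S$ for the restriction of $z$ to the colors in $S$.

\begin{defi}\label{def:flat}
Let $1\le r<k$ and $\kappa\ge1$. A distribution $\pi$ on $\Lambda_1\times\dots\times\Lambda_k$ is \emph{$(r,\kappa)$-flat} if, for every $C\subseteq[k]$ with $|C|\le r$, the marginal of $\pi$ on $C$ is pointwise at most $\kappa$ times the uniform distribution. A \emph{$\pi$-planting} is a random placement $x\in\Omega_{[k]}$ whose labels are drawn from $\pi$, and whose positions are uniform in $[n]^k$ and independent of the labels.
\end{defi}

A \emph{random board} is a uniformly distributed board, and plantings are always independent of it. If $\bX$ is a random board and $z$ is an independent uniform element of $\Omega_D$, then $\peb{\bX}{z}$ is again uniformly distributed.

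\subsection{The splitting game}

The following game is a version of the syntactic game of \cite{CFIKLS24} for the measure that counts atomic formulas. Its only moves are splits and closings. A \emph{configuration} is a partition $(\cA,\cB)$ of the set of all boards into a \emph{left side} $\cA$ and a \emph{right side} $\cB$. In particular, every pebbled copy that Duplicator might want is present from the start.

\begin{game}[The Splitting Game]\label{game}
Spoiler grows a binary tree $\cT$. Each node $\gnode{\cA}{\cB}{s}$ consists of a configuration and a positive integer, its \emph{counter}. Initially $\cT$ is a single open leaf. At an open leaf $\gnode{\cA}{\cB}{s}$, Spoiler may make one of the following moves.
\begin{itemize}
\item \textsf{Split-Left}: He attaches two open leaves $\gnode{\cA_1}{\cB_1}{s_1}$ and $\gnode{\cA_2}{\cB_2}{s_2}$ with $\cA=\cA_1\cup\cA_2$ and $s=s_1+s_2$.
\item \textsf{Split-Right}: He does the same, with $\cB=\cB_1\cup\cB_2$ in place of $\cA=\cA_1\cup\cA_2$.
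\item \textsf{Close}: He names a test that accepts exactly the boards in $\cA$, and the leaf becomes closed.
\end{itemize}
Spoiler wins if he closes all the leaves, in which case $\cT$ is \emph{closed}. Otherwise Duplicator wins.
\end{game}

In \cite{CFIKLS24}, a structure that is split off from one side is discarded. Here it moves to the other side, so that every board has a side at every node. The side of a board at an inner node is determined by its sides at the two children. A closed tree with root counter $s$ has at most $s$ leaves and fewer than $2s$ nodes. We say that a formula \emph{defines} $(\cA,\cB)$ if it accepts exactly the boards in $\cA$.

\begin{lem}\label{lem:follow}
Suppose that a formula over tests of depth $d$ and size $s$ defines $(\cA,\cB)$. Then there is a closed tree with root $\gnode{\cA}{\cB}{s}$ and height at most $d\lceil\log s\rceil$, in which every configuration is defined by a formula over tests of depth $d$ and size at most $s$.
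\end{lem}

\begin{proof}
Spoiler follows the formula, skipping gates of fan-in one. At a disjunction of $j\ge2$ subformulas, he plays \textsf{Split-Left}. The two children are defined by the disjunction of the first $\lceil j/2\rceil$ subformulas and by the disjunction of the others, and their counters are the sizes of these two disjunctions. At a conjunction, he plays \textsf{Split-Right} in the same way, and at a test he plays \textsf{Close}. Each gate contributes at most $\lceil\log s\rceil$ splits to a branch.
\end{proof}

\subsection{Critical placements}

\begin{defi}\label{def:critical}
Fix a configuration and a board $\bX$. For nonempty $D\subseteq[k]$, a placement $z\in\Omega_D$ is \emph{critical for $\bX$} if all the copies $\peb{\bX}{z_S}$ with $S\subsetneq D$ lie on one side, and $\peb{\bX}{z}$ lies on the other side. The board $\bX$ is \emph{$\gamma$-calm} if, for every nonempty $D\subseteq[k]$, the fraction of placements in $\Omega_D$ that are critical for $\bX$ is at most $(\gamma/n)^{|D|}$.
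\end{defi}

When the configuration belongs to a node $v$ of a game tree, we say ``critical at $v$'' and ``calm at~$v$''.

\section{Shallow Formulas vs.\ Random Boards}\label{sec:calm}

We show that nearly all boards are calm in a configuration defined by a shallow formula. This is the only place where the switching lemma is used.

We begin with a standard observation on decision trees. Let $g$ be a Boolean function, let $w$ be an input, and write $w^B$ for $w$ with the variables in $B$ flipped. A set $B$ is a \emph{minimal block of $g$ at $w$} if $g(w^B)\ne g(w)$, while $g(w^{B'})=g(w)$ for all $B'\subsetneq B$.

\begin{lem}\label{lem:blocks}
If $g$ has a decision tree of depth at most $t$, then $g$ has at most $t^j$ minimal blocks of size $j$ at every input.
\end{lem}

\begin{proof}
A minimal block $B$ at $w$ contains one of the at most $t$ variables queried on input $w$, say~$\sigma$. This settles the case $j=1$. If $j\ge2$, then $g(w^{\{\sigma\}})=g(w)$, and $B\setminus\{\sigma\}$ is a minimal block of size $j-1$ at $w^{\{\sigma\}}$. The lemma follows by induction.
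\end{proof}

\begin{prop}\label{prop:calm}
Consider a configuration defined by a formula over tests of depth $d$ and size at most $n^k$. Let
\[
\xi=2+\frac{k\log n}{d}\qquad\text{and}\qquad\lambda=(c_0\xi)^{d+2}.
\]
For every integer $t\ge1$, the fraction of boards that are not $4\lambda t$-calm is at most $n^k2^{-t}$.
\end{prop}

\begin{proof}
Let $f$ be the function computed by the formula, and let $p=1/(2\lambda)$. Take two independent random boards $\bX^0$ and $\bX^1$, and introduce one Boolean variable $w_\sigma$ for each slot $\sigma$. Let $\bX^w$ be the board that gives each slot $\sigma$ the label $\bX^{w_\sigma}(\sigma)$, and put $g(w)=f(\bX^w)$.

For fixed $\bX^0$ and $\bX^1$, each test becomes a function of at most two of the variables, and so it has a formula of depth $2$ and size at most $8$. Hence $g$ has a formula of depth $d+2$ and size at most $8n^k$. Let $\rho$ be an independent $p$-random restriction. Call the outcome $(\bX^0,\bX^1,\rho)$ \emph{wild} if the restricted function $g|_\rho$ has decision-tree depth at least $t$. Since $1+\log(8n^k)/(d+2)\le\xi$, Theorem~\ref{thm:hms} gives $\Pr[\text{wild}]\le2^{-t}$.

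Let $\bX=\bX^w$, where $w$ extends $\rho$ by setting all free variables to $0$. Given $\rho$, the labels of $\bX$ and the labels $\bX^1(\sigma)$ of the free slots $\sigma$ are independent and uniform. Therefore $\bX$ is a random board. Moreover, given $\bX$, each slot $\sigma$ is free independently with probability $p$, and if it is free, then $\bX^1(\sigma)$ is an independent uniform label. By Markov's inequality, all boards except a fraction $n^k2^{-t}$ satisfy
\[
\Pr[\text{wild}\mid\bX]\le n^{-k}.
\]
We fix such a board $\bX$, condition on it, and show that it is $4\lambda t$-calm.

Let $D\subseteq[k]$ have size $j\ge1$, and let $\varphi$ be the fraction of placements in $\Omega_D$ that are critical for~$\bX$. Say that $z=(a_i,\ell_i)_{i\in D}$ is \emph{offered} if, for each $i\in D$, the slot $(i,a_i)$ is free and $\ell_i=\bX^1(i,a_i)$. Each $z$ is offered with probability $\prod_{i\in D}p/|\Lambda_i|=(pn)^j/|\Omega_D|$. So the number $Y$ of offered critical placements has expectation $(pn)^j\varphi$.

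An offered placement is determined by its slots, so $Y\le n^k$ always. If $z$ is offered and $S\subseteq D$, then $f(\peb{\bX}{z_S})$ is the value of $g|_\rho$ at the input whose ones are the slots of $z_S$. Thus the slots of an offered critical placement form a minimal block of $g|_\rho$ at the all-zero input. By Lemma~\ref{lem:blocks}, we have $Y\le t^j$ unless the outcome is wild. It follows that
\[
(pn)^j\varphi\le t^j+n^k\cdot n^{-k}\le(2t)^j,
\]
that is, $\varphi\le(4\lambda t/n)^j$.
\end{proof}

\section{Duplicator's Copies}\label{sec:copies}

We now come to the central argument. It concerns an arbitrary closed tree in which most boards are calm, and it makes no further reference to formulas.

\begin{thm}\label{thm:copies}
Let $h,\gamma\ge1$, and let $\cT$ be a closed tree with root $\gnode{\cA}{\cB}{s}$ and height at most $h$. Suppose that, at each node of $\cT$, the fraction of boards that are not $\gamma$-calm is at most $\eta$. Let $\pi$ be $(r,\kappa)$-flat, let $\bX$ be a random board, and let $x$ be a $\pi$-planting. Then
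\[
\Pr\bigl[\peb{\bX}{x}\in\cA\bigr]\ \le\ 2^k\kappa\bigl(\Pr[\bX\in\cA]+2s\eta\bigr)\ +\ \kappa s\Bigl(\frac{6hk\gamma}{n}\Bigr)^{r+1}.
\]
\end{thm}

\begin{proof}
Given $\bX$ and $x$, Duplicator makes the $2^k$ copies
\[
\bX_S=\peb{\bX}{x_S},\qquad S\subseteq[k].
\]
Call the pair $(\bX,x)$ \emph{good} if $\bX_{[k]}\in\cA$, and every copy $\bX_S$ with $|S|\le r$ lies in $\cB$ and is $\gamma$-calm at every node of $\cT$. By flatness, the distribution of such a copy is at most $\kappa$ times the uniform distribution on boards. Hence
\begin{equation}\label{eq:good}
\Pr[\bX_{[k]}\in\cA]\le\Pr[\text{good}]+2^k\kappa\bigl(\Pr[\bX\in\cA]+2s\eta\bigr).
\end{equation}
It remains to bound the probability that the pair is good.

For a good pair, Duplicator walks from the root of $\cT$ to a leaf, breaking ties by some fixed rule. She keeps a node $v$, a set $P$ of \emph{committed} colors, and a \emph{target} set $A$ of colors. They satisfy the following invariant.

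\medskip
\noindent\emph{Invariant.} We have $P\subsetneq A$ and $|P|\le r<|A|$. At $v$, all the copies $\bX_S$ with $P\subseteq S\subsetneq A$ lie on one side, and $\bX_A$ lies on the other side.
\medskip

She starts at the root, with $P=\varnothing$ and with $A$ an inclusion-minimal set such that $\bX_A\in\cA$. Since the pair is good, such a set exists and has more than $r$ elements. So the invariant holds.

Suppose that $v$ is an inner node. The copies $\bX_P$ and $\bX_A$ lie on opposite sides at $v$, and hence also at some child $u$ of $v$. Let $A'$ be an inclusion-minimal set with $P\subseteq A'\subseteq A$ such that $\bX_P$ and $\bX_{A'}$ lie on opposite sides at $u$. Then $A'\ne P$, and by minimality the placement $x_{A'\setminus P}$ is critical for $\bX_P$ at $u$. There are two cases.
\begin{itemize}
\item \textsf{Descend}: If $|A'|>r$, she replaces $v$ by $u$ and $A$ by $A'$. The invariant holds by the choice of~$A'$.
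\item \textsf{Commit}: If $|A'|\le r$, she writes down the pair $(A'\setminus P,\,u)$, replaces $P$ by $A'$, and stays at~$v$. Here $A'\ne A$, because $|A|>r$. The invariant still holds, since it now speaks about fewer copies.
\end{itemize}
Each step moves down the tree or enlarges $P$, so she reaches a leaf. Let $(B_1,u_1),\dots,(B_m,u_m)$ be the pairs that she has written down, in order, where possibly $m=0$. Put $P_j=B_1\cup\dots\cup B_j$, so that $P=P_m$ at the end. Let $B_*$ consist of the $r+1-|P|$ smallest colors of the final set $A\setminus P$. The \emph{record} of the walk consists of the leaf, the sequence of pairs, and the set $B_*$. The sets $B_1,\dots,B_m,B_*$ are disjoint and nonempty, and together they contain exactly $r+1$ colors.

\medskip
\noindent\textbf{Claim 1.} There are at most $s(6hk)^{r+1}$ possible records.
\medskip

There are at most $s$ choices for the leaf. The leaf determines the branch that Duplicator followed. Every $u_j$ is a child of an inner node of that branch, so it is one of at most $2h$ nodes. Now list the colors of $B_1,\dots,B_m,B_*$, one set after another. Attach to each color the node $u_j$ of its set, or the symbol $*$, together with a bit that says whether the color is the first of its set. The leaf and this list determine the record. The number of lists is at most $(2k(2h+1))^{r+1}\le(6hk)^{r+1}$, which proves the claim.

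\medskip
\noindent\textbf{Claim 2.} For each possible record, the probability that $(\bX,x)$ is good and produces this record is at most $\kappa(\gamma/n)^{r+1}$.
\medskip

Fix the record. If a good pair produces it, then the following two events occur.
\begin{enumerate}
\item[(a)] For each $j\in[m]$, the board $\bX_{P_{j-1}}$ is $\gamma$-calm at $u_j$, and $x_{B_j}$ is critical for $\bX_{P_{j-1}}$ at $u_j$.
\item[(b)] For each $i\in B_*$, pebble $i$ lies on a slot read by the test that closes the leaf.
\end{enumerate}
Event (a) follows from goodness and the rule for \textsf{Commit}. For (b), the invariant at the leaf says that the test distinguishes $\bX_A$ from $\bX_{A\setminus\{i\}}$, and these two boards differ only at the slot of pebble~$i$.

Event (a) depends only on $\bX$ and $x_P$. Suppose for a moment that $x_P$ is uniform in $\Omega_P$. Given $\bX$ and $x_{P_{j-1}}$, the placement $x_{B_j}$ is then uniform, so the $j$-th condition in (a) holds with probability at most $(\gamma/n)^{|B_j|}$. The earlier conditions are determined by $\bX$ and $x_{P_{j-1}}$. Hence (a) has probability at most $(\gamma/n)^{|P|}$. Since $|P|\le r$, flatness shows that its probability under the actual distribution of $x$ is at most $\kappa(\gamma/n)^{|P|}$.

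Event (b) depends only on the positions of the pebbles in $B_*$. These positions are uniform and independent of $\bX$ and $x_P$. A test reads at most one slot of each color, so (b) has probability at most $n^{-|B_*|}$, independently of (a). Since $|P|+|B_*|=r+1$ and $\gamma\ge1$, the claim follows.

\medskip
The two claims give $\Pr[\text{good}]\le\kappa s(6hk\gamma/n)^{r+1}$. Together with \eqref{eq:good}, this proves the theorem.
\end{proof}

Two features of the proof deserve attention. The labels of the last pebbles may be completely determined by the committed ones. This does no harm, because the leaf is charged for their \emph{positions}, and this is why the exponent is $r+1$ and not $r$. Also, Claim~1 is the step that distinguishes formulas from circuits, since in a tree a leaf determines its branch.

Combining Theorem~\ref{thm:copies} with Proposition~\ref{prop:calm} yields the method used in the rest of the paper.

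\begin{method}[The Planting Method]\label{method}
There is an absolute constant $c_1$ such that the following holds with
\[
L=L(n,k,d)=\Bigl(2+\frac{k\log n}{d}\Bigr)^{c_1d}.
\]
Let $\pi$ be $(r,\kappa)$-flat, let $\bX$ be a random board, and let $x$ be a $\pi$-planting. Suppose that a formula over tests of depth $d$ accepts $\peb{\bX}{x}$ with probability $1$, and accepts $\bX$ with probability at most $2^{-k-2}/\kappa$. Then its size is at least
\[
\frac{1}{2\kappa}\Bigl(\frac{n}{L}\Bigr)^{r+1}.
\]
\end{method}

\begin{proof}
Let $s$ be the size. We may assume that $s\le n^k$ and $\kappa\le n^k$, since otherwise the bound is trivial. Lemma~\ref{lem:follow} gives a closed tree of height at most $h=2dk\log n$. Apply Proposition~\ref{prop:calm} at each of its nodes with $t=\lceil6k\log n\rceil\le7k\log n$. The hypotheses of Theorem~\ref{thm:copies} then hold with $\gamma=4\lambda t$ and $\eta=n^{-5k}$. We have $2^k\kappa\cdot2s\eta\le2^{k+1}n^{-3k}\le1/4$, and therefore
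\[
1\le\frac14+\frac14+\kappa s\Bigl(\frac{6hk\gamma}{n}\Bigr)^{r+1}.
\]
Since $k\log n\le d\xi$, we have
\[
6hk\gamma\le336\,d\,(k\log n)^3\lambda\le336\,d^4\xi^3(c_0\xi)^{d+2}.
\]
As $\xi\ge2$, this is at most $\xi^{c_1d}=L$ for a suitable absolute constant $c_1$.
\end{proof}

The loss $L$ is negligible in the range that concerns us:
\begin{equation}\label{eq:L}
\text{if } d\log k=o(\log n),\text{ then } L(n,k,d)=n^{o(1)}.
\end{equation}
Indeed, $\log L\le c_1d\log k+c_1d\log(2+(\log n)/d)$. The second term is $o(\log n)$ because $d=o(\log n)$, and $y\log(2+1/y)\to0$ as $y\to0$.

\begin{exa}[$k$-SUM and $k$-XOR]\label{exa:sum}
Let $\Gamma$ be the group $\Z/2^w\Z$ or $(\Z/2\Z)^w$, where $w=\lceil k\log n\rceil+k+2$. The input consists of $k$ lists of $n$ elements of $\Gamma$, written in binary. The question is whether one can pick one element from each list so that the sum is zero. Such an input is a board with $\Lambda_i=\Gamma$, and every literal is a test. The uniform distribution on zero-sum tuples is $(k-1,1)$-flat, and a random board has a solution with probability at most $n^k2^{-w}\le2^{-k-2}$. So formulas of depth $d$ need size at least $\frac12(n/L)^k$. Thus the meet-in-the-middle algorithm, which takes about $n^{\lceil k/2\rceil}$ steps, has no counterpart among shallow formulas.
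\end{exa}

\section{Hiding a Subgraph}\label{sec:gadgets}

To apply the method to $\SUB(G)$, we must force a rare relation among $k$ labels by conditions on pairs of labels, while small sets of labels remain almost free.

\subsection{Gadgets}

Let $G$ be a graph on $[k]$. A \emph{$G$-gadget} $H$ is a graph on the disjoint union of label sets $\Lambda_1,\dots,\Lambda_k$, with edges between $\Lambda_i$ and $\Lambda_j$ only if $ij\in E(G)$. A \emph{solution} of $H$ is a tuple $(\ell_1,\dots,\ell_k)\in\prod_i\Lambda_i$ in which $\ell_i$ and $\ell_j$ are adjacent for all $ij\in E(G)$. We require that a solution exists. The \emph{density} of $H$ is the fraction of tuples that are solutions. We call $H$ \emph{$(r,\kappa)$-flat} if the uniform distribution on its solutions is $(r,\kappa)$-flat.

\begin{lem}\label{lem:gadget}
If there is an $(r,\kappa)$-flat $G$-gadget of density at most $2^{-k-2}n^{-k}/\kappa$, then every formula of depth $d$ for $\SUB(G)$ has size at least $(n/L)^{r+1}/(2\kappa)$.
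\end{lem}

\begin{proof}
Turn a board into an input for $\SUB(G)$ by making two slots adjacent exactly when their labels are adjacent in the gadget. Every literal becomes a test, so a formula for $\SUB(G)$ becomes a formula over tests of the same size and depth. It accepts every board in which a solution has been planted. By a union bound over the $n^k$ choices of positions, it accepts a random board with probability at most $2^{-k-2}/\kappa$. Now apply Method~\ref{method}.
\end{proof}

\subsection{Highly connected patterns}

A graph is \emph{$r$-connected} if it has more than $r$ vertices and remains connected after the deletion of any fewer than $r$ of them. In particular, $K_k$ is $(k-1)$-connected.

\begin{thm}[\cite{LSS89}]\label{thm:lss}
Let $r\ge1$, and let $G$ be an $r$-connected graph on $[k]$. There are vectors $u_1,\dots,u_k\in\R^{k-r}$, any $k-r$ of which are linearly independent, such that $u_i$ and $u_j$ are orthogonal whenever $i$ and $j$ are distinct and non-adjacent.
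\end{thm}

For $K_k$ and $r=k-1$, one simply takes $u_1=\dots=u_k=1$. So our results on cliques do not depend on this theorem.

In general, the vectors can be chosen to have integer entries. To see this, take any $w_1,\dots,w_k\in\R^{k-r}$. For $i=1,\dots,k$ in turn, let $u_i'$ be the projection of $w_i$ onto the orthogonal complement of $\{u_j':j<i,\ ij\notin E(G)\}$. The map $w\mapsto u'$ fixes the tuple $u$, sends rational tuples to rational tuples, and always produces the required orthogonalities. Every vertex has at most $k-r-1$ non-neighbors, whose vectors $u_j$ are therefore linearly independent. Hence the map is continuous at $u$. Since linear independence is an open condition, it suffices to take a rational $w$ close to $u$ and to clear denominators in $u'$.

\begin{prop}\label{prop:behrend}
Fix $r\ge1$, an $r$-connected graph $G$ on $[k]$, and a real $\alpha>0$. For every $n$, there is a $G$-gadget whose label sets have a common size $N$, such that:
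\begin{enumerate}
\item[(a)] $n^\alpha\le N\le n^{\alpha+o(1)}$;
\item[(b)] the density is at most $1/N$;
\item[(c)] the gadget is $(r,\kappa)$-flat with $\kappa=2^{O(\sqrt{\log n})}$.
\end{enumerate}
The asymptotic notation depends only on $G$, $r$ and $\alpha$.
\end{prop}

\begin{proof}
Take integer vectors $u_1,\dots,u_k$ as in Theorem~\ref{thm:lss}, and let
\[
Z=\Bigl\{y\in\Z^k:\sum_iy_iu_i=0\Bigr\}.
\]
This is a lattice of rank $r$. Any $r$ coordinates determine an element of $Z$, because the vectors $u_i$ at the other $k-r$ coordinates are linearly independent. Fix $r$ linearly independent elements of $Z$, and let $\beta$ bound the absolute values of their entries.

Let $q=\lceil2^{\sqrt{\log n}}\rceil$, and let $m$ be least such that $N=(2q+1)^m$ is at least $n^\alpha$. Then (a) holds, and $m=O(\sqrt{\log n})$. Let each $\Lambda_i$ be a copy of $\{-q,\dots,q\}^m$. Call a tuple $(\ell_1,\dots,\ell_k)$ of labels \emph{balanced} if $(\ell_1(e),\dots,\ell_k(e))\in Z$ for every $e\in[m]$. A balanced tuple is determined by any $r$ of its labels.

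The integer combinations of our $r$ elements of $Z$ with coefficients in $[0,q/(r\beta)]$ are distinct and lie in $\{-q,\dots,q\}^k$. There are at least $(q/(r\beta))^r\ge((2q+1)/(3r\beta))^r$ of them. So there are at least $N^r(3r\beta)^{-rm}$ balanced tuples. The Gram matrix $(\ell_i\cdot\ell_j)_{i,j}$ of a tuple takes at most $(2mq^2+1)^{k^2}$ values. Hence some matrix $M$ is the Gram matrix of at least $N^r/\kappa$ balanced tuples, where
\[
\kappa=(3r\beta)^{rm}(2mq^2+1)^{k^2}=2^{O(\sqrt{\log n})}.
\]
For $ij\in E(G)$, make $\ell\in\Lambda_i$ and $\ell'\in\Lambda_j$ adjacent if and only if
\[
\ell\cdot\ell=M_{ii},\qquad\ell'\cdot\ell'=M_{jj},\qquad\ell\cdot\ell'=M_{ij}.
\]
Every tuple with Gram matrix $M$ is a solution, so there are at least $N^r/\kappa$ solutions.

We claim that every solution is balanced. Every tuple of labels satisfies
\begin{equation}\label{eq:square}
\sum_{e=1}^m\Bigl\|\sum_{i=1}^k\ell_i(e)\,u_i\Bigr\|^2=\sum_{i,j=1}^k(u_i\cdot u_j)(\ell_i\cdot\ell_j).
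\end{equation}
Only the terms with $i=j$ or $ij\in E(G)$ contribute to the right-hand side. Since $G$ has no isolated vertex, a solution has $\ell_i\cdot\ell_j=M_{ij}$ in all of these terms. So the right-hand side takes the same value at every solution. Some solution is balanced, so this value is zero. The left-hand side of \eqref{eq:square} then shows that every solution is balanced.

Consequently there are at most $N^r$ solutions, and the density is at most $N^{r-k}\le1/N$. This proves (b). If $|C|\le r$, then a choice of labels on $C$ extends to at most $N^{r-|C|}$ solutions. Its probability under the uniform distribution on solutions is therefore at most $\kappa N^{-|C|}$. This proves~(c).
\end{proof}

\begin{thm}\label{thm:connected}
Fix $r\ge1$ and an $r$-connected graph $G$ on $[k]$. Every formula of depth $d$ for $\SUB(G)$ has size at least
\[
\bigl(n/L(n,k,d)\bigr)^{r+1}\cdot2^{-O(\sqrt{\log n})},
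\]
where the implied constant depends only on $G$. For $d=o(\log n)$, this is $n^{r+1-o(1)}$.
\end{thm}

\begin{proof}
Apply Proposition~\ref{prop:behrend} with $\alpha=k+1$. For large $n$, the density is at most $n^{-k-1}\le2^{-k-2}n^{-k}/\kappa$. The result follows from Lemma~\ref{lem:gadget} and \eqref{eq:L}.
\end{proof}

\subsection{Large patterns}

The constant in Proposition~\ref{prop:behrend}(c) grows too quickly with $k$ to be of use when $k$ is large compared with $\log n$. We avoid this by placing independent gadgets on $O(k)$ cliques of constant size. The price is a small constant fraction of the exponent.

\begin{defi}
Let $b\ge2$ be an integer, and let $0<\eps<1/4$. A graph on $[k]$ is \emph{$(b,\eps)$-mixing} if it has a clique of size $b$, and every set of at most $(1-\eps)k$ vertices contains at most a fraction $\eps/2$ of its cliques of size $b$.
\end{defi}

\begin{thm}\label{thm:mixing}
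For all $b$ and $\eps$, there is an $n_0$ such that the following holds for all $n\ge n_0$, all $k$ and all $d$. If $G$ is a $(b,\eps)$-mixing graph on $[k]$, then every formula of depth $d$ for $\SUB(G)$ has size at least
\[
\bigl(n/L(n,k,d)\bigr)^{(1-\eps)k}\cdot n^{-4\eps k}.
\]
\end{thm}

\begin{proof}
We may assume that $L\le n$. Let $r=\lfloor(1-\eps)k\rfloor$, so that $1\le r<k$, and let $T=\lceil2k/\eps^2\rceil\le3k/\eps^2$. Choose cliques $Q_1,\dots,Q_T$ of size $b$ in $G$, independently and uniformly. By Hoeffding's inequality, a given set of at most $r$ vertices contains more than $\eps T$ of them with probability at most $e^{-\eps^2T/2}\le e^{-k}$. There are at most $2^k$ such sets. So we can fix the cliques in such a way that every set of at most $r$ vertices contains $Q_j$ for at most $\eps T$ indices $j$.

Let $H_0$ be the $K_b$-gadget of Proposition~\ref{prop:behrend} with $\alpha=\eps^2$. Its label sets have size $N$, where $n^{\eps^2}\le N\le n^{\eps^2+o(1)}$, and it is $(b-1,\kappa_0)$-flat with $\kappa_0=n^{o(1)}$. These parameters do not depend on $k$ or $G$. Identify each $Q_j$ with the vertex set of $K_b$.

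We define a $G$-gadget $H$. A label of color $i$ has one component for each $j$ with $i\in Q_j$, taken from the label set of $H_0$ that corresponds to $i$. (If there is no such $j$, the only label is the empty tuple.) For $ii'\in E(G)$, two labels of colors $i$ and $i'$ are adjacent if their $j$-components are adjacent in $H_0$ for every $j$ with $i,i'\in Q_j$. Since each $Q_j$ is a clique of $G$, a solution of $H$ is the same thing as a sequence of $T$ solutions of $H_0$. Hence the density of $H$ is at most $N^{-T}\le n^{-2k}$, and the $T$ parts of a uniform solution are independent.

Let $|C|\le r$. If $Q_j\not\subseteq C$, then the marginal of the $j$-th part on $Q_j\cap C$ is at most $\kappa_0$ times uniform. If $Q_j\subseteq C$, then it is at most $\kappa_0N$ times uniform, because each solution of $H_0$ has probability at most $\kappa_0N^{-(b-1)}$. So $H$ is $(r,\kappa)$-flat with
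\[
\kappa=(\kappa_0N^\eps)^T\le n^{(3\eps+o(1))k},
\]
where the $o(1)$ term does not depend on $k$. For $n\ge n_0(b,\eps)$, we thus have $2^{k+2}\kappa\le n^{4\eps k}\le n^k$. Lemma~\ref{lem:gadget} applies, and it gives the stated bound because $r+1\ge(1-\eps)k$.
\end{proof}

\section{The Formula Size of Clique}\label{sec:clique}

\subsection{Cliques of fixed and growing size}

We can now prove the main result.

\begin{thm}\label{thm:main}
Let $k=k(n)\ge2$ and $d=d(n)\ge2$ satisfy $d\log k=o(\log n)$. The least size of a formula of depth $d$ for $k$-Clique on $n$-vertex graphs is
\[
n^{(1-o(1))k}.
\]
If $k$ and $d$ are both fixed, then it is at least $n^k\cdot2^{-O(\sqrt{\log n})}$.
\end{thm}

\begin{proof}
Exhaustive search has depth $2$ and size $\binom nk\binom k2\le n^k$.

For the lower bound, take $k$ disjoint classes of $n'=\lfloor n/k\rfloor$ vertices each, and set to $0$ every edge variable that does not join two different classes. A formula for $k$-Clique then becomes a formula for $\SUB(K_k)$ with classes of size $n'$. The hypothesis gives $n'=n^{1-o(1)}$, and \eqref{eq:L} gives $L(n',k,d)=n^{o(1)}$.

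Fix $0<\eps<1/4$, and choose $b\ge2$ with $(1-\eps)^b\le\eps/2$. If $k\ge b$, then $K_k$ is $(b,\eps)$-mixing, since $\binom cb\le(c/k)^b\binom kb$ for $c\le k$. In this case Theorem~\ref{thm:mixing} gives the lower bound $n^{(1-5\eps-o(1))k}$. For each of the finitely many values $k<b$, Theorem~\ref{thm:connected} with $r=k-1$ gives $n^{k-o(1)}$. Since $\eps$ was arbitrary, the first assertion follows.

If $k$ and $d$ are fixed, then $L$ is polylogarithmic in $n$, and the second assertion follows from Theorem~\ref{thm:connected}.
\end{proof}

\begin{cor}\label{cor:circuits}
Fix $d\ge2$, and let $k=k(n)\le n^{o(1)}$ tend to infinity. Every circuit of depth $d$ for $k$-Clique, with AND and OR gates of arbitrary fan-in applied to literals, has at least $n^{(1-o(1))k/(d-1)}$ gates.
\end{cor}

\begin{proof}
In a circuit of depth $d$ with $S$ gates, at most $\sum_{j<d}(S-1)^j\le S^{d-1}$ paths lead from the output gate to a gate. Each gate reads at most $n^2$ literals. So the circuit unfolds into a formula of depth $d$ and size at most $n^2S^{d-1}$, and Theorem~\ref{thm:main} applies.
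\end{proof}

The same unfolding applies to Example~\ref{exa:sum}, where there are $n^{1+o(1)}$ literals if $k\le n^{o(1)}$. For fixed $d$, it gives the unconditional circuit lower bound $n^{\Omega(k/d)}$ for the $k$-list versions of $k$-SUM and $k$-XOR with $O(k\log n)$ bits per element. This is the order of growth that is obtained conditionally in \cite{Lin26}.

\subsection{Other patterns}

\begin{cor}\label{cor:multipartite}
Let $G$ be a fixed complete multipartite graph with $k$ vertices, at least two parts, and a largest part of size $a$. If $3\le d=o(\log n)$, then the least size of a formula of depth $d$ for $\SUB(G)$ is $n^{k-a+1\pm o(1)}$.
\end{cor}

\begin{proof}
The graph $G$ is $(k-a)$-connected, so Theorem~\ref{thm:connected} gives the lower bound. For the upper bound, take a disjunction over the $n^{k-a}$ ways of placing the vertices outside a largest part. In each disjunct, check the edges among these vertices, and search separately for each of the other $a$ vertices. This formula has depth $3$ and size $O(n^{k-a+1})$.
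\end{proof}

A typical graph on $k$ vertices is only about $k/2$-connected. Nevertheless, its exponent is close to~$k$.

\begin{cor}\label{cor:random}
For every $\delta>0$, all but a fraction $o_k(1)$ of the graphs $G$ on $[k]$ have the following property. If $d=o(\log n)$, then formulas of depth $d$ for $\SUB(G)$ have size at least $n^{(1-\delta)k}$ for all large $n$. The same bound holds for deciding whether an uncolored $n$-vertex graph contains $G$ as a subgraph, and for deciding whether it contains $G$ as an induced subgraph.
\end{cor}

\begin{proof}
Choose $0<\eps<\min\{1/4,\delta/5\}$, and $b\ge2$ with $(1-\eps)^b\le\eps/4$. Let $G$ be a uniformly random graph on $[k]$. The number of $b$-cliques inside a set $C\subseteq[k]$ has mean $\binom{|C|}b2^{-\binom b2}$, and changing one edge changes it by at most $k^{b-2}$. By the bounded differences inequality, it deviates from its mean by more than $k^{b-1/4}$ with probability at most $2\exp(-4k^{3/2})$. So, with probability $1-o_k(1)$, no such deviation occurs for any of the $2^k$ sets $C$. In that case $G$ has $\Theta(k^b)$ cliques of size $b$, and a set of at most $(1-\eps)k$ vertices contains at most a fraction $(1-\eps)^b+o_k(1)$ of them. For large $k$, the graph $G$ is then $(b,\eps)$-mixing, and Theorem~\ref{thm:mixing} gives the lower bound $n^{(1-5\eps-o(1))k}$.

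For the uncolored problems, we use the fact that almost all graphs are rigid, meaning that the identity is their only endomorphism (see \cite{HN04}). Let $G$ be rigid. Take an input for $\SUB(G)$ with classes of size $\lfloor n/k\rfloor$, and pad it to $n$ vertices with isolated ones. A subgraph isomorphic to $G$ avoids the padding, since a rigid graph on $k\ge2$ vertices has no isolated vertex. Composing its embedding with the coloring gives an endomorphism of $G$, so this subgraph is properly colored. Conversely, every properly colored copy of $G$ in such an input is induced. Hence both uncolored problems restrict to $\SUB(G)$.
\end{proof}

\subsection{Quantifiers and built-in relations}

Consider a finite relational schema consisting of the edge symbol $E$ and some \emph{built-in} symbols. For each $n$, fix an arbitrary interpretation of the built-in symbols on $[n]$. These may include a linear order and arithmetic, and they need not be computable.

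\begin{cor}\label{cor:logic}
Fix $k\ge2$. For all sufficiently large $n$, no first-order sentence of quantifier rank less than $k$ over this schema defines $k$-Clique on the graphs with vertex set $[n]$. Hence the least quantifier rank and the least number of quantifiers of such a sentence are both exactly $k$.
\end{cor}

\begin{proof}
Up to logical equivalence, there are finitely many sentences of quantifier rank less than~$k$. In each of them, expand the quantifiers into conjunctions and disjunctions over $[n]$, and evaluate the equalities and the built-in atoms. The result is a formula of constant depth and size $O(n^{k-1})$. By Theorem~\ref{thm:main}, it does not compute $k$-Clique when $n$ is large. On the other hand, the usual existential sentence for $k$-Clique has $k$ quantifiers.
\end{proof}

Spoiler wins the $j$-round multi-structural game on two sets of structures exactly when a sentence with $j$ quantifiers separates them \cite{Imm81,FLRV21}. So, for large $n$, Duplicator wins the $(k-1)$-round game between the $n$-vertex graphs with a $k$-clique and those without one, whatever the built-in relations are.

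\section{Open Problems \& Future Directions}\label{sec:open}

The most immediate question is whether constant-depth \emph{circuits} for $k$-Clique also need size $n^{k-o(1)}$. Our count of records depends on the tree structure. Moreover, an algorithm that knows the labels in Proposition~\ref{prop:behrend} can find a planted clique by meeting in the middle. A proof for circuits would therefore seem to need different graphs as well as a different argument. The corresponding question in logic is whether Corollary~\ref{cor:logic} remains true, for arbitrary built-in relations, with the number of variables in place of the quantifier rank.

For complete multipartite patterns, the exponent in Corollary~\ref{cor:multipartite} equals the tree-depth. For which other patterns is this so? Our bounds say little about paths and trees, and they do not settle the conjecture that the exponent is $\Omega(\mathrm{td}(G))$ for all $G$ (see \cite{KR20}).

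Finally, for fixed $k$ and $d$, our lower bound for $k$-SUM is within a polylogarithmic factor of $n^k$, whereas our lower bound for $k$-Clique loses a factor $2^{O(\sqrt{\log n})}$. This loss comes from Behrend's construction. Can it be removed, or can shallow formulas save more than a polylogarithmic factor over exhaustive search?

\end{document}
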